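\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{rema}{Remark}

\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\HT}{\overline{\rm HT}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}

\begin{document}

\title[Aperiodic classes and heterodimensional cycles]{Partial hyperbolicity, aperiodic classes and heterodimensional cycles}
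\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Far from homoclinic tangencies, a $C^1$-generic diffeomorphism is known to be partially hyperbolic. We prove that, unless it has a robust heterodimensional cycle, each of its chain-recurrence classes is moreover a homoclinic class. In particular, generic diffeomorphisms far from homoclinic bifurcations have no aperiodic class.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The pieces of a partially hyperbolic diffeomorphism}
Let $M$ be a compact boundaryless manifold of dimension $d$. The recurrent dynamics of a hyperbolic diffeomorphism of $M$ is organized by its periodic orbits: by Smale's spectral theorem, each piece is the \emph{homoclinic class} of a hyperbolic periodic orbit, that is, the closure of the transverse intersections of its invariant manifolds.

For a general diffeomorphism the pieces are the \emph{chain-recurrence classes}: two points are in the same class when arbitrarily fine periodic pseudo-orbits pass through both. For a $C^1$-generic diffeomorphism, a class with a periodic point is a homoclinic class \cite{BC}. The remaining classes are called \emph{aperiodic}. They have no natural continuation under perturbation, and when $d\geq 3$ they occur for locally generic diffeomorphisms \cite{BD1}.

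\begin{defi}
A compact invariant set is \emph{partially hyperbolic} if it has a dominated splitting $E^s\oplus E^c_1\oplus\dots\oplus E^c_k\oplus E^u$ with $E^s$ uniformly contracted, $E^u$ uniformly expanded and $\dim E^c_i=1$. A diffeomorphism is \emph{partially hyperbolic} if, for some filtration, the maximal invariant set of every level is partially hyperbolic.
\end{defi}

\begin{defi}
A \emph{homoclinic tangency} is a non-transverse intersection between the invariant manifolds of a hyperbolic periodic orbit. A \emph{heterodimensional cycle} is the union of two hyperbolic periodic orbits $O,O'$ with different stable dimensions, of an orbit in $W^u(O)\cap W^s(O')$ and of an orbit in $W^u(O')\cap W^s(O)$. It has \emph{co-index one} if these dimensions differ by one. A \emph{robust heterodimensional cycle} is a pair of transitive hyperbolic sets with different stable dimensions whose continuations are linked in the same way for all $C^1$-close diffeomorphisms.
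\end{defi}

Crovisier, Sambarino and Yang \cite{CSY} proved that every diffeomorphism is a $C^1$-limit of diffeomorphisms with a homoclinic tangency or of partially hyperbolic ones. They asked whether, in the second case, homoclinic classes are generically the only classes. We strengthen their theorem as follows.

\begin{mainthm}
Every $f\in\diff^1(M)$ is a limit of diffeomorphisms with a homoclinic tangency, or of partially hyperbolic diffeomorphisms $g$ such that
\begin{itemize}
\item[--] either every chain-recurrence class of $g$ is a homoclinic class,
\item[--] or $g$ has a robust heterodimensional cycle.
\end{itemize}
\end{mainthm}

The motivation is the conjecture of Palis \cite{P}, according to which hyperbolicity is dense far from homoclinic tangencies and heterodimensional cycles. Two kinds of classes could contradict it in the $C^1$-topology: aperiodic classes and non-hyperbolic homoclinic classes. The Main Theorem rules out the first kind, in every dimension. Here are the closest earlier results.
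\begin{itemize}
\item[--] \cite{PS} proved the conjecture on surfaces.
\item[--] \cite{C3} showed that, generically far from tangencies and cycles, an aperiodic class is a minimal set with a one-dimensional central bundle and neutral central dynamics. That paper creates cycles when a minimal set has a twisted geometry, or is neutral and strictly contained in its class. The existence of neutral minimal classes was left open. Their non-existence is predicted by a conjecture of Crovisier, see \cite[Conjecture 2]{W}.
\item[--] \cite{Y} showed that, generically far from tangencies, aperiodic classes are not Lyapunov stable.
\item[--] \cite{CP} proved that, generically far from tangencies and cycles, finitely many hyperbolic attractors attract an open and dense set. The classes of saddle type are not covered by that result.
\item[--] \cite{W} found weak periodic orbits inside any generic non-hyperbolic homoclinic class.
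\end{itemize}

\subsection{Precise statement}
Let $\HT$ be the closure in $\diff^1(M)$ of the set of diffeomorphisms with a homoclinic tangency.

\begin{thm}\label{main}
There is a dense $G_\delta$ subset $\cG$ of $\diff^1(M)\setminus\HT$ such that, if $f\in\cG$ has an aperiodic class $\C$, then:
\begin{enumerate}
\item for any neighborhood $U$ of $\C$, there are diffeomorphisms arbitrarily close to $f$ with a heterodimensional cycle of co-index one contained in $U$;
\item $f$ has a robust heterodimensional cycle.
\end{enumerate}
\end{thm}

Generic elements of $\diff^1(M)\setminus\HT$ are partially hyperbolic \cite{CSY}, and their classes with periodic points are homoclinic classes \cite{BC}. The Main Theorem is therefore a consequence of the second item.

\subsection{Creating a cycle near a minimal set}\label{ss.local}
Theorem~\ref{main} comes from a local result which needs no genericity.

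Call \emph{neutral set} an infinite minimal set $K$ with a partially hyperbolic splitting $E^s\oplus E^c\oplus E^u$, $\dim E^c=1$, such that every invariant measure on $K$ has zero Lyapunov exponent along $E^c$. A \emph{central plaque family} is a continuous family of $C^1$ arcs $\D_z$, tangent to $E^c_z$ at $z\in K$, such that $f$ sends a uniform neighborhood of $z$ in $\D_z$ into $\D_{f(z)}$.

The half-plaques are indexed by the half-lines of $E^c$, which form a double cover of $K$ on which $Df$ acts. Either this cover is the union of two invariant copies of $K$ (the \emph{orientable case}), or it is minimal (the \emph{non-orientable case}). Its minimal subsets are the \emph{sides} of $K$. These are the central models of \cite{C2}.

\begin{defi}
A side is \emph{thin trapped} for $f$ if its half-plaques contain continuous families of arbitrarily short non-trivial closed arcs $[z,a]$, each of which is sent by $f$ into the next one and misses its outer endpoint. The set $K$ is \emph{balanced} if, for every central plaque family, some side is thin trapped for $f$ and some side (possibly the same) is thin trapped for $f^{-1}$.
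\end{defi}

\begin{thm}\label{main2}
Let $K$ be a balanced neutral set of $f\in\diff^1(M)$. For any neighborhoods $U$ of $K$ and $\cU$ of $f$, some $g\in\cU$ has a heterodimensional cycle of co-index one contained in $U$.
\end{thm}

The difficulty is that a cycle requires several connections at once, whereas all the orbits near $K$ visit the same places: a perturbation which makes one connection tends to destroy the others. So we do not use connecting lemmas. Near $K$ the dynamics is a skew product of interval maps over a horseshoe. We attach to it an integer $\nu$, which counts attracting layers, and we show that $\nu$ cannot change along a deformation unless a cycle appears. It then suffices to produce one perturbation with a different value of $\nu$.

In the orientable case, a push along $E^c$ does it. In the non-orientable case there is no such push. If $K$ has positive entropy, a counting argument gives the cycle directly. If $K$ has zero entropy, we make the central dynamics hyperbolic at a small scale. This bounds $\nu$, although $\nu$ is unbounded for $f$.

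Some ingredients have relatives in the literature. Continuation in the absence of strong connections is used in \cite{CP}. Alternating attractors and repellers of interval skew products are described in \cite{KV}, and cycles born in an attractor--repeller collision are observed in \cite{CKP}. Section~\ref{s.positive} builds on the passage from strong homoclinic intersections to cycles \cite{BD2,C3}. Section~\ref{s.zero} is related to the approximation of Lipschitz functions by locally flat ones \cite{AGPP} and to the density of mode-locking for continuously forced maps \cite{Z}.

\medskip
\paragraph{\bf Organization of the paper.}
Section~\ref{s.pre} lists the results we quote, and Section~\ref{s.implies} derives Theorem~\ref{main} from Theorem~\ref{main2}. The skew product is built in Section~\ref{s.model}. Section~\ref{s.proof} reduces Theorem~\ref{main2} to three propositions, proved in Sections~\ref{s.invariance}, \ref{s.positive} and~\ref{s.zero}. Section~\ref{s.consequences} proves the corollaries below.

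\subsection{Consequences. Dynamics far from homoclinic bifurcations}

\begin{cor}\label{c.far}
Among the diffeomorphisms which are not $C^1$-limits of diffeomorphisms with a homoclinic tangency or a heterodimensional cycle, a generic one has no aperiodic class. In particular it has at most countably many chain-recurrence classes.
\end{cor}

\begin{cor}\label{c.hyp}
A generic $f\in\diff^1(M)\setminus\HT$ is hyperbolic as soon as each of its homoclinic classes is hyperbolic.
\end{cor}

\begin{rema}
By Corollary~\ref{c.hyp}, the $C^1$ conjecture of Palis is equivalent to the hyperbolicity of each homoclinic class of a generic diffeomorphism far from tangencies and cycles. We do not prove this. Nor do we exclude aperiodic classes for generic $f\notin\HT$ having robust cycles, as Bonatti's finiteness conjecture \cite{B} would require.
\end{rema}

\section{Preliminary definitions and results}\label{s.pre}

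\subsection{Genericity results}
The \emph{index} of a hyperbolic periodic orbit is its stable dimension. A diffeomorphism is \emph{Kupka--Smale} if its periodic orbits are hyperbolic and their stable and unstable manifolds meet transversally. Such diffeomorphisms are dense.

\begin{thm}[{\cite[Theorem 1.1]{CSY}}]\label{t.csy}
For generic $f\in\diff^1(M)\setminus\HT$, any aperiodic class has a partially hyperbolic splitting $E^s\oplus E^c\oplus E^u$ with $\dim E^c=1$, and all its invariant measures have zero exponent along $E^c$.
\end{thm}

\begin{thm}[\cite{BD2}]\label{t.bd}
A diffeomorphism with a heterodimensional cycle of co-index one is a $C^1$-limit of diffeomorphisms with a robust heterodimensional cycle.
\end{thm}

\subsection{Central plaques}
The next statement is due to Crovisier \cite{C3}. We indicate how to read it from \cite[Section 4]{CSY}. The formulation of thin trapping by continuous families of arcs is obtained in the proof of Proposition 4.5 there.

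\begin{prop}\label{p.quoted}
Let $f$ be $C^1$-generic and let $K$ be a neutral set with a central plaque family. The chain-recurrence class of $K$ contains a periodic point in each of the following cases:
\begin{itemize}
\item[(a)] some side is thin trapped neither for $f$ nor for $f^{-1}$;
\item[(b)] every side is thin trapped for $f$, and none is for $f^{-1}$.
\end{itemize}
\end{prop}

In case (a), \cite[Theorem 4.1(2)]{CSY} gives a chain-recurrent central segment. It lies in a chain-transitive set close to $K$, so by \cite{C1} it is accumulated by periodic orbits close to $K$. Their central exponents are small, and \cite[Corollary 4.4]{CSY} applies. In case (b), small plaques are chain-stable by \cite[Theorem 4.1(3)]{CSY}, and \cite[Proposition 4.5]{CSY} applies.

The plaque families constructed in \cite{HPS} are \emph{coherent}: there is $\delta_0>0$ such that, for $z\in K$, any point $z'$ with $\sup_{n\in\ZZ}d(f^nz,f^nz')\leq\delta_0$ belongs to $\D_z$. (The reason is recalled in Lemma~\ref{l.curves}(2).)

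\subsection{Expansive minimal sets}

\begin{thm}[\cite{M}]\label{t.mane}
A compact metric space which carries a minimal expansive homeomorphism is totally disconnected.
\end{thm}

\section{Theorem \ref{main2} implies Theorem \ref{main}}\label{s.implies}

Let $\C$ be an aperiodic class of a generic $f\notin\HT$ and let $K\subset\C$ be minimal. It is infinite, and neutral by Theorem~\ref{t.csy}. Fix any central plaque family. By Proposition~\ref{p.quoted}(a), each side is thin trapped for $f$ or for $f^{-1}$. By (b), applied to $f$ and to $f^{-1}$, both possibilities occur. Hence $K$ is balanced and Theorem~\ref{main2} gives the first item.

By Theorem~\ref{t.bd}, $f$ is then in the closure of the open set of diffeomorphisms with a robust heterodimensional cycle. The boundary of an open set is nowhere dense, so we may remove it from $\cG$. This gives the second item. \qed

\section{Symbolic central models}\label{s.model}

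From now on $f,K,U,\cU$ are as in Theorem~\ref{main2}.

\subsection{Expansiveness}

\begin{lemma}\label{l.expansive}
The restriction of $f$ to $K$ is expansive. Hence $K$ is totally disconnected.
\end{lemma}

\begin{proof}
Use a coherent plaque family, with $\delta_0$ small. Call \emph{$\delta$-pair} a pair of distinct points of $K$ whose full orbits stay within distance $\delta$. We first observe:
\begin{itemize}
\item[($*$)] for each $\delta>0$ there is $\delta'>0$ such that any $\delta_0$-pair $(z,z')$ with $d(z,z')<\delta'$ is a $\delta$-pair.
\end{itemize}
Indeed, each of the two points lies in the plaque of the other, in opposite directions. Given a side, one of them therefore lies in a half-plaque of the other which belongs to this side. A side thin trapped for $f$ then controls the future, and a side thin trapped for $f^{-1}$ controls the past. It follows from ($*$) that the distance along the orbit of a $\delta_0$-pair is bounded away from zero.

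Assume that $\delta$-pairs exist for every $\delta$. The orbit closure of a $\delta$-pair consists of $\delta$-pairs, so by minimality every point of $K$ belongs to one. Take a $\delta$-pair $(z,z')$ and a much closer pair $(z',z'')$. These three points lie in $\D_z$, and the middle one forms $2\delta$-pairs with points on both sides of it. Considering the orbit closure of this triple, we see that every point of $K$ has this property, for every small $\delta$.

Let $\delta'$ be associated by ($*$) to $\delta_0/2$. For $z\in K$, let $P_z\subset\D_z$ be the compact set made of $z$ and of the points forming a $\delta_0$-pair with $z$. Any point of $P_z$ which is $\delta'$-close to $z$ is accumulated on both sides by $P_z$. So $P_z$ has no gap there: it contains a neighborhood of $z$ in $\D_z$ of uniform size.

Now take a family of very short arcs trapped by $f$, and fix one of them, based at $z$. Let $z_n\in\D_z$ be the image by $f^n$ of the outer endpoint of the corresponding arc at $f^{-n}(z)$. The sequence $(z_n)$ is strictly monotone, so the $(z_n,z_{n+1})$ are $\delta_0$-pairs whose distance goes to $0$. But $d(f^{-n}z_n,f^{-n}z_{n+1})$ is bounded below, since the trapping is strict and the side is compact. This contradicts ($*$). The last assertion is Theorem~\ref{t.mane}.
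\end{proof}

\subsection{Charts}
Let $d_s=\dim E^s$ and $d_u=\dim E^u$. Since the central exponents vanish, there are $\lambda\in(0,1)$ and a continuous Euclidean norm on $T_KM$, making the three bundles orthogonal, such that
\begin{equation}\label{e.rates}
\|Df_{|E^s}\|<\lambda^2,\qquad \|Df^{-1}_{|E^u}\|<\lambda^2,\qquad \lambda<\|Df_{|E^c}\|<\lambda^{-1}.
\end{equation}
We write diffeomorphisms near $f$ as $g(p)=\exp_{f(p)}\xi_g(p)$ and set $d_i(g,g')=\|\xi_g-\xi_{g'}\|_{C^i}$ for $i=0,1$. Balls for these distances are convex.

We fix $\varepsilon>0$ small, so that the $d_1$-ball of radius $\varepsilon$ at $f$ lies in $\cU$ and Lemma~\ref{l.curves} holds. Then we fix $\theta>0$ much smaller. \emph{The letter $C$ denotes constants which depend neither on $\theta$ nor on any later choice.}

Choose $r>0$ small, and then a finite partition of $K$ into clopen sets $K_a$ with diameters much smaller than $\theta r$ and than an expansivity constant. The itineraries conjugate $f_{|K}$ to an infinite minimal subshift $(X,\sigma)$. Call a pair $ab$ \emph{admissible} if it occurs in $X$, and let $\Sigma$ be the space of sequences whose consecutive pairs are admissible. For $m\geq1$, let $\Sigma_m\subset\Sigma$ be the set of sequences all of whose words of length $2m+1$ occur in $X$. The $\Sigma_m$ are infinite irreducible subshifts of finite type which decrease to $X$.

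Write points of $\RR^d$ as $(y,t)$ with $y\in\RR^{d_s}\times\RR^{d_u}$ and $t\in\RR$, and use the norm $|y|+|t|$. We call $t$ the \emph{height}. Pick $z_a\in K_a$ and let $\varphi_a=\exp_{z_a}\circ L_a$, where $L_a$ sends the three factors isometrically onto the three bundles. In the orientable case we make $L_a$ respect the invariant orientation of $E^c$.

For $ab$ admissible, the derivative of $\varphi_b^{-1}f\varphi_a$ on $B(0,2r)$ is $\theta$-close to a block-diagonal matrix $A_{ab}$ whose blocks satisfy~\eqref{e.rates}. Let $c_{ab}$ be its central entry. When $d_1(f,g)<\varepsilon$ and $d_0(f,g)<\theta r$, a fixed bump function at scale $r$ gives a diffeomorphism $g_{ab}$ of $\RR^d$, equal to $\varphi_b^{-1}g\varphi_a$ on $B(0,r)$ and to $A_{ab}$ outside $B(0,2r)$, with
\begin{equation}\label{e.linear}
\|Dg_{ab}-A_{ab}\|\leq C(\theta+d_1(f,g)).
\end{equation}

Since all central exponents vanish, $\frac1n\log\|Df^n_{|E^c}\|$ goes to $0$ uniformly on $K$. So for each $\kappa>0$ there is $N_\kappa$, depending only on $\kappa$, $f$ and $K$, such that for $m\geq N_\kappa$, $\om\in\Sigma_m$ and $n\geq1$,
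\begin{equation}\label{e.neutral}
\big|\log|c_{\om_0\om_1}\cdots c_{\om_{n-1}\om_n}|\,\big|\leq(\kappa+C\theta)n+CN_\kappa.
\end{equation}

\subsection{Central curves}

\begin{lemma}\label{l.curves}
For $g$ as above and $\om\in\Sigma$, there is a $C^1$ map $\gamma_{g,\om}\colon\RR\to\RR^{d-1}$ with $|\gamma_{g,\om}|\leq 1$ and $|\gamma'_{g,\om}|\leq1$, such that:
\begin{enumerate}
\item $g_{\om_0\om_1}$ sends the curve $\{(\gamma_{g,\om}(t),t)\}$ onto the curve of $\sigma\om$. It acts on heights by a diffeomorphism $h_{g,\om}$ of $\RR$. Both $\gamma_{g,\om}$ and $h_{g,\om}$ depend continuously on $(g,\om)$ for the $C^1$-topology on compact sets.
\item Any bounded full orbit of the sequence $(g_{\om_i\om_{i+1}})_{i\in\ZZ}$ lies on these curves.
\item If $\om,\om'$ agree on $[-k,k]$, then $\sup|\gamma_{g,\om}-\gamma_{g',\om'}|\leq C(\lambda^k+d_0(g,g'))$.
\item Transversally to the curves, a periodic orbit has $d_s$ contracting and $d_u$ expanding eigenvalues.
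\end{enumerate}
\end{lemma}

\begin{proof}
This is the graph transform of \cite[Section 5]{HPS}. By \eqref{e.rates} and \eqref{e.linear}, the maps $g_{ab}$ act on bounded graphs with small Lipschitz constant over the center-unstable coordinates. They contract by $\lambda$ the distance to such a graph, measured along the stable coordinates. This gives invariant center-unstable graphs, which contain the orbits bounded in the past and satisfy the estimate (3). The inverse maps give center-stable graphs, and the curve is the intersection of the two. The invariant cone fields give the $C^1$ statements and (4).
\end{proof}

We write $h^n_{g,\om}$, $n\in\ZZ$, for the compositions along the orbit of $\om$. For $\om\in X$, let $\tau(\om)$ be the height in the chart $\varphi_{\om_0}$ of the point of $K$ with itinerary $\om$. We extend $\tau$ continuously to $\Sigma$. Over $X$ we have $h_{f,\om}(\tau(\om))=\tau(\sigma\om)$, and the curves of $f$ form a central plaque family for $K$.

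\subsection{Strips and loops}
Choose open sets $V_a$ with $K_a\subset V_a\subset U$, and smooth functions $\chi_a\colon M\to[0,1]$ equal to $1$ near $\overline{V_a}$, with disjoint supports contained in $\varphi_a(B(0,r))$. Put $V=\bigcup V_a$. The charts define a height function $t$ near $\overline V$. Choose $\eta_0\in(0,\theta r)$ small and $m_0$ large, and let
$$\cV=\{g:\ d_1(f,g)<\varepsilon,\ d_0(f,g)<\eta_0\}.$$
By Lemma~\ref{l.curves}(3) we can assume that $\varphi_{\om_0}(\gamma_{g,\om}(t),t)\in V_{\om_0}$ whenever $g\in\cV$, $\om\in\Sigma_{m_0}$ and $|t-\tau(\om)|\leq\eta_0$.

A \emph{strip} over $\Sigma_m$, $m\geq m_0$, is a family of compact intervals $I(\om)\subset[\tau(\om)-\eta_0,\tau(\om)+\eta_0]$ which depend only on $\om_{-m},\dots,\om_m$. It is also a strip over $\Sigma_{m'}$ for $m'\geq m$. For $g\in\cV$ let
$$\La^m_g=\{(\om,t):\ \om\in\Sigma_m,\ h^n_{g,\om}(t)\in I(\sigma^n\om)\text{ for all }n\in\ZZ\},\qquad \La_g^\infty=\bigcap_m\La_g^m.$$
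By Lemma~\ref{l.curves}(2), $\La^m_g$ is identified with the compact $g$-invariant set of points whose orbit stays in $V$, with itinerary in $\Sigma_m$ and heights in the strip. Its fibers are intervals, possibly empty. By Lemma~\ref{l.curves}(3) it varies upper semi-continuously with $g\in\cV$ for the distance $d_0$.

The strip is \emph{isolating} for $g$ if $t\in\Int I(\om)$ for all $(\om,t)\in\La^m_g$. It is \emph{trapped} for $g$ if $h_{g,\om}(I(\om))\subset\Int I(\sigma\om)$ for all $\om$. A trapped strip is isolating.

Sequences of $\Sigma_m$ are the paths in a strongly connected graph whose vertices are the words of length $2m+1$ of $X$. Fix a vertex. A \emph{loop} is a closed path at this vertex along which the product of the $c_{ab}$ is positive. Loops can be concatenated. A loop $B$ of length $n$ gives a periodic sequence $B^\infty$ and an increasing return map $R_B=h^n_{g,B^\infty}$.

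Let $P_g(B)$ be the set of fixed points of $R_B$ which lie in $\La^m_g$. We say that $B$ is \emph{regular} for $g$ if they are all hyperbolic. They are then finite in number and alternately \emph{attracting} and \emph{repelling} for $R_B$, with indices $d_s+1$ and $d_s$ for $g$. Two consecutive ones are joined by orbits of $\La^m_g$ going from the repelling one to the attracting one. For a Kupka--Smale $g\in\cV$ we set
$$N_g(B)=\#\{\text{attracting points of }P_g(B)\},\qquad \nu_m(g)=\min_{B}N_g(B).$$

\subsection{Central perturbations}
Let $Y^s$ be the flow of the vector field $\sum_a\chi_a\cdot(\varphi_a)_*\partial_t$. For a $C^1$ function $\psi$ on $M$, put
$$g[\psi](p)=Y^{\psi(p)}(g(p)).$$
If $g(p)\in V$ and $\psi(p)$ is small, this adds $\psi(p)$ to the height of $g(p)$ and keeps its coordinate $y$. For small $\psi$,
\begin{equation}\label{e.size}
d_0(g,g[\psi])\leq C\|\psi\|_\infty,\qquad d_1(g,g[\psi])\leq C\|D\psi\|_\infty+C'\|\psi\|_\infty,
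\end{equation}
where $C'$ depends on the $\chi_a$. Each time we use this, $\|\psi\|_\infty$ can be taken arbitrarily small once the $\chi_a$ are fixed.

\section{Proof of Theorem \ref{main2}}\label{s.proof}

The proof relies on three propositions, established in the next sections.

\begin{prop}\label{p.invariance}
Consider a strip over $\Sigma_m$ and a connected open set $\cW\subset\cV$. Assume that for each $g\in\cW$ the strip is isolating and $\La^m_g$ contains no heterodimensional cycle. Then $\nu_m$ takes the same value at all the Kupka--Smale elements of $\cW$.
\end{prop}

\begin{prop}\label{p.positive}
Assume that $f_{|K}$ has positive entropy and that some strip is trapped for $f$. If $\theta$ has been chosen small enough, some $g\in\cV$ has a heterodimensional cycle of co-index one in $V$.
\end{prop}

\begin{prop}\label{p.zero}
Assume that $f_{|K}$ has zero entropy, and fix a strip. For any $\mu>0$ there is a Kupka--Smale $g\in\cV$ with $d_0(f,g)<\mu$ such that $\nu_m(g)$ stays bounded as $m\to\infty$.
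\end{prop}

Suppose that no $g\in\cV$ has a cycle of co-index one in $V$. By Lemma~\ref{l.curves}(4), no set $\La^m_g$ then contains a heterodimensional cycle. We look for a contradiction.

\subsection{The orientable case}
All the maps $h_{g,\om}$ are increasing. A continuous function $\alpha$ on $X$ is an \emph{upward barrier} for $g$ if $h_{g,\om}(\alpha(\om))>\alpha(\sigma\om)$ for all $\om$. \emph{Downward barriers} are defined by the opposite inequality.

Let $g_s=Y^s\circ f$ and take $\eta>0$ very small. The curves of $g_s$ are $C|s|$-close to those of $f$. By~\eqref{e.linear}, the height of $f_{ab}(y,t)$ is $C\theta$-Lipschitz in $y$. Hence, for $\om\in X$, $|t-\tau(\om)|\leq\eta$ and $|s|\leq4\eta$,
\begin{equation}\label{e.push}
|h_{g_s,\om}(t)-h_{f,\om}(t)-s|\leq C\theta|s|\leq|s|/2.
\end{equation}

We claim that there are $s_0\in(-\eta,0]$ and functions $\alpha_1<\beta<\alpha_2$, all $\eta$-close to $\tau$, such that $\alpha_1,\alpha_2$ are upward barriers for $g_s$ when $s_0\leq s\leq4\eta$, and $\beta$ is a downward barrier for $g_{s_0}$. Since $K$ is balanced, up to reversing the orientation there are two cases.
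\begin{itemize}
\item[--] The upper side is thin trapped for $f$ and for $f^{-1}$. Then $f$ has barriers of both kinds above $\tau$ and arbitrarily close to it. We choose three of them and $s_0=0$.
\item[--] The lower side is thin trapped for $f$ and the upper side for $f^{-1}$. Then $f$ has upward barriers $\alpha_1<\tau<\alpha_2$. We take $\beta=\tau$ and $s_0<0$ close to $0$.
\end{itemize}
In both cases the claim follows from~\eqref{e.push}. We also get $h_{g_{4\eta},\om}(\alpha_1(\om))>\alpha_2(\sigma\om)$.

All these inequalities are strict. They persist if we replace the three functions by locally constant approximations, $X$ by $\Sigma_m$ with $m$ large, and each $g_s$ by a nearby diffeomorphism. The strip $[\alpha_1,\alpha_2]$ is thus isolating on a connected open neighborhood $\cW$ of the arc $(g_s)_{s_0\leq s\leq4\eta}$.

Near $g_{s_0}$, each return map sends $[\alpha_1,\beta]$ into its interior, so $\nu_m\geq1$. Near $g_{4\eta}$, the set $\La^m_g$ is empty, so $\nu_m=0$. This contradicts Proposition~\ref{p.invariance}.

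\subsection{The non-orientable case}
The unique side is thin trapped for $f$ and for $f^{-1}$. So over $X$ there are continuous families of arbitrarily small intervals $I(\om)$ and $J(\om)$, containing $\tau(\om)$ in their interiors, with
$$h_{f,\om}(I(\om))\subset\Int I(\sigma\om),\qquad h_{f,\om}(\Int J(\om))\supset J(\sigma\om).$$
As before we may take them locally constant. The inclusions then hold over $\Sigma_m$ for $m$ large, and for all $g\in\cV$ with $d_0(f,g)$ small.

Fix one such family $I_0$; it is our strip. Choose $\mu>0$ such that it is trapped for every $g$ in the convex set $\cW=\{g\in\cV:\ d_0(f,g)<\mu\}$.

Given $k$, choose strictly nested families $I_0\supset J_1\supset I_1\supset\dots\supset I_{k-1}\supset J_k$. For $m$ large and $g$ close to $f$, the return map of any loop sends each of the $k$ disjoint intervals $[\max J_j,\max I_{j-1}]$ into its interior. Hence $\nu_m(g)\geq k$ for the Kupka--Smale $g$ close to $f$. By Proposition~\ref{p.invariance}, the same holds throughout $\cW$. Therefore
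$$\nu_m(g)\xrightarrow[m\to\infty]{}\infty\quad\text{for every Kupka--Smale }g\in\cW.$$
If $f_{|K}$ has zero entropy, this contradicts Proposition~\ref{p.zero}. Otherwise Proposition~\ref{p.positive} gives a cycle. This proves Theorem~\ref{main2}. \qed

\section{Counting attracting layers: proof of Proposition \ref{p.invariance}}\label{s.invariance}

We drop the index $m$. Since the strip is isolating, regularity of a loop $B$ is an open condition on $g\in\cW$, and the points of $P_g(B)$ then vary continuously.

Let $A,B$ be regular loops and let $\om=A^{-\infty}wB^{\infty}$, where $w$ is a loop or is empty. Along $\om$, the successive return maps converge in the $C^1$-topology to $R_A$ in the past and to $R_B$ in the future. This gives the first three of the following facts.
\begin{itemize}
\item[(F1)] An orbit of $\La_g$ over $\om$ goes from a point of $P_g(A)$ to a point of $P_g(B)$.
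\item[(F2)] If $p\in P_g(A)$ is attracting, exactly one orbit over $\om$ on the central curves stays near the orbit of $p$ in the remote past. We say that it \emph{leaves} $p$. It depends continuously on $g$ and on the part of $\om$ which follows $A^{-\infty}$.
\item[(F3)] If $q\in P_g(B)$ is attracting, a small interval around $q$ is contracted into itself by all the maps close to $R_B$. So convergence to $q$ is an open condition.
\item[(F4)] If $g$ is Kupka--Smale, no orbit of $\La_g$ goes from an attracting point to a repelling one. Indeed the manifolds involved have dimensions $d_u$ and $d_s$, and $d_u+d_s<d$.
\end{itemize}

For a regular loop $B$ and any loop $w$, let $F_g(B,w)$ be the number of attracting points $b\in P_g(B)$ such that the orbit leaving $b$ over $B^{-\infty}wB^\infty$ lies in $\La_g$ and converges to $b$.

\begin{lemma}\label{l.formula}
If $g\in\cW$ is Kupka--Smale, then $\nu(g)=\min_wF_g(B,w)$ for every loop $B$.
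\end{lemma}

\begin{proof}
We first show that $N_g(wB^k)\leq F_g(B,w)$ for $k$ large. Consider points $p_k\in P_g(wB^k)$ which converge along a subsequence. The limit orbit lies over $B^{-\infty}wB^\infty$ and goes from some $p^-\in P_g(B)$ to some $p^+\in P_g(B)$.

Along the block $B^k$, the orbit of $p_k$ travels from a neighborhood of $p^+$ to a neighborhood of $p^-$. If $p^+$ is attracting, it stays near $p^+$ by (F3), and $p^-=p^+$. If $p^-$ is repelling, the same argument applies backwards. The remaining case is excluded by (F4). So $p^-=p^+$, and the orbit of $p_k$ spends all but a bounded time near this periodic orbit. In particular it has the same type for $k$ large.

The attracting points of $P_g(wB^k)$ thus accumulate only on the $F_g(B,w)$ homoclinic orbits of attracting points. Two of them cannot converge to the same one, because a repelling point between them would converge to it too. This proves the inequality, and so $\nu(g)\leq\min_wF_g(B,w)$.

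Conversely we show that $F_g(B,A^k)\leq N_g(A)$ for any loop $A$ and $k$ large. Let $b$ be a point counted by $F_g(B,A^k)$ for infinitely many $k$. Seen from the beginning of the block $A^k$, its homoclinic orbits converge to the orbit leaving $b$ over $B^{-\infty}A^\infty$. By (F1) and (F4), the latter tends to an attracting point $c(b)\in P_g(A)$.

By (F3), the homoclinic orbits then stay near $c(b)$ until a bounded time before the end of $A^k$. Seen from this end, they converge to the orbit leaving $c(b)$ over $A^{-\infty}B^\infty$. That orbit tends to an attracting point by (F4), and this point is $b$ by (F3). Hence $b\mapsto c(b)$ is injective. For $k$ large only such points $b$ are counted, which concludes.
\end{proof}

\begin{lemma}\label{l.path}
If $B$ is regular along a path $(g_s)$ in $\cW$, then $F_{g_s}(B,w)$ is independent of $s$, for each loop $w$.
\end{lemma}

\begin{proof}
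Follow an attracting point $b_s$ and the orbit $O_s$ leaving it over $B^{-\infty}wB^\infty$. The set $S$ of parameters for which $O_s$ lies in $\La_{g_s}$ and converges to $b_s$ is open, by (F2), (F3) and since the strip is isolating. It remains to see that $S$ is closed.

Let $s\in\overline S$. Then $O_s\subset\La_{g_s}$, so it converges to some $q\in P_{g_s}(B)$. Suppose that $q\neq b_s$. By (F3), $q$ is repelling. No attracting point lies strictly between $q$ and $b_s$: for nearby parameters the orbit passes near $q$ at a late time, and such a point would prevent it from reaching the continuation of $b_s$. So $q$ and $b_s$ are consecutive, and some orbit of $\La_{g_s}$ goes from $q$ to $b_s$. Together with $O_s$ it forms a heterodimensional cycle, which is excluded.
\end{proof}

By these two lemmas, $\nu$ takes the same value at two Kupka--Smale diffeomorphisms joined by a path along which some loop stays regular. To get past the bifurcations of one loop, we use a second one.

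\begin{proof}[Proof of Proposition \ref{p.invariance}]
Since $\Sigma_m$ is infinite and irreducible, there are loops $A,B$ such that $A^\infty$ and $B^\infty$ have different orbits under the shift. Let $g_0\in\cW$. The parts of $\La_{g_0}$ over these two orbits are disjoint compact subsets of $M$. Choose neighborhoods $O_A,O_B$ of them with disjoint closures. By upper semi-continuity, for $g$ near $g_0$ the regularity of $A$ depends only on the restriction of $g$ to $O_A$, and similarly for $B$.

Let $\chi$ be a smooth function equal to $1$ on $O_A$ and to $0$ on $O_B$. For Kupka--Smale $g_1,g_2$ close enough to $g_0$, define $g_3$ by $\xi_{g_3}=\chi\xi_{g_1}+(1-\chi)\xi_{g_2}$. Then $A$ is regular along the segment $[g_1,g_3]$ and $B$ is regular along $[g_3,g_2]$. Both are regular on a ball around $g_3$, in which we pick a Kupka--Smale $g_4$. We get $\nu(g_1)=\nu(g_4)=\nu(g_2)$.

So $\nu$ extends to a locally constant function on the connected set $\cW$.
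\end{proof}

\section{The positive entropy case: proof of Proposition \ref{p.positive}}\label{s.positive}

Let $h>0$ be the entropy of $f_{|K}$. Put $\delta=\min(h,|\log\lambda|)/20$ and $\kappa=\delta/10$. These numbers do not depend on $\theta$. Take $m\geq\max(N_{\kappa/4},N_\theta)$ such that the trapped strip is defined over $\Sigma_m$, and let $h'\geq h$ be the entropy of $\Sigma_m$.

\medskip
\paragraph{\bf Many close periodic orbits.}
By the Perron--Frobenius theorem, $\Sigma_m$ has $O(e^{h'k})$ words of length $k$. Also, for infinitely many $n$ the number of loops of length $n$ is at least a fixed multiple of $e^{h'n}$ (concatenate two closed paths with the same sign). We consider such an $n$, large.

Since the strip is trapped, each loop $B$ has a point $p_B\in P_f(B)$. Sort the loops of length $n$ according to the height of $p_B$ up to $e^{-\delta n}$, and to the word of $B^\infty$ on $[-n/20,n/20]$. One of the classes, $\cL$, has more than $e^{3h'n/4}$ elements. By Lemma~\ref{l.curves}(3),
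$$d(p_A,p_B)\leq Ce^{-\delta n}\quad\text{for }A,B\in\cL.$$
Only $O(ne^{h'n/2})$ loops give a sequence of period less than $n$. So we can fix $A\in\cL$ such that $A^\infty$ has minimal period $n$.

\medskip
\paragraph{\bf A word which occurs once.}
Let $D>1$ bound the Lipschitz constants of the elements of $\cV$. Fix an integer $J\geq4\log D/\delta$ and put $L=\lfloor n/J\rfloor$, so that $D^L\leq e^{\delta n/4}$. For $B\in\cL$, let $\om=A^{-\infty}BA^\infty$, with $B$ in the positions $[0,n)$, and consider the $J$ blocks $[jL,(j+1)L)$, $0\leq j<J$.

Suppose that the word in each block also occurs elsewhere in $\om$. Then at least half of these words occur further to the left, or at least half occur further to the right. By periodicity of $A^\infty$, the displacements can be taken at most $3n$. Reading $\om$ in the appropriate direction, one recovers $B$ from the list of these blocks, their displacements, the words in the other blocks and the last $n-JL<J$ letters. This leaves $O(n^Je^{h'n/2})$ possibilities, fewer than $\#\cL$.

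So we can fix $B\in\cL$ and $i_0\in[0,n)$ such that the word $\om_{i_0}\cdots\om_{i_0+L-1}$ occurs only once in $\om$. In particular it does not occur in $A^\infty$.

\medskip
\paragraph{\bf Splitting the orbit of $p_A$.}
By \eqref{e.linear} and \eqref{e.neutral}, the central exponent of $p_A$ has modulus at most $C\theta$. Its central eigenvalue is positive. We use Franks' lemma \cite{F} to make this eigenvalue equal to $1$, and then unfold it. This gives $f_1\in\cV$, with $d_1(f,f_1)\leq C\theta$ and $d_0(f,f_1)$ arbitrarily small, having two hyperbolic $n$-periodic points $p,q$ of indices $d_s+1$ and $d_s$, and an orbit going from $q$ to $p$. These three orbits follow the orbit of $p_A$ as closely as we wish.

\medskip
\paragraph{\bf An orbit from $p$ to $q$ with a single jump.}
We work in the charts along $\om$, with $F_i=(f_1)_{\om_i\om_{i+1}}$ and $A_i=A_{\om_i\om_{i+1}}$. Let $x_i$ represent $f_1^i(p)$ for $i<0$, $f^i(p_B)$ for $0\leq i<n$, and $f_1^i(q)$ for $i\geq n$. The errors $e_i=F_i(x_i)-x_{i+1}$ vanish outside $[-1,n)$ and are at most $Ce^{-\delta n}$.

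We look for a sequence $(x_i+\zeta_i)$ which is an orbit, except that its height receives an increment $s$ at the step $i_0$. The equations are
\begin{equation}\label{e.solve}
\zeta_{i+1}-A_i\zeta_i-s\,\mathbf 1_{i=i_0}\,\partial_t=e_i+G_i(\zeta_i),
\end{equation}
where $G_i(\zeta)=F_i(x_i+\zeta)-F_i(x_i)-A_i\zeta$ vanishes at $0$ and is $C\theta$-Lipschitz. We use the norm $\|\zeta\|=\sup_ie^{\kappa|i-i_0|}|\zeta_i|$.

The linear map of $(\zeta,s)$ on the left of \eqref{e.solve} has a right inverse, obtained as follows. The stable component is summed from the past and the unstable one from the future; this converges since $\lambda^2e^\kappa<1$. The central component is summed from the past for $i\leq i_0$ and from the future for $i>i_0$, and the equation at $i_0$ then defines $s$. By \eqref{e.neutral}, central products of length $k$ and their inverses are at most $Ce^{\kappa k/2}$, so these sums converge too. The norm of this inverse is bounded independently of $\theta$ and $n$.

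For $\theta$ small, the contraction principle therefore gives a solution of \eqref{e.solve} with
$$\|\zeta\|+|s|\leq Ce^{(\kappa-\delta)n}\leq e^{-3\delta n/4}.$$
The points $z_i=\varphi_{\om_i}(x_i+\zeta_i)$ are asymptotic to the orbit of $p$ in the past and to that of $q$ in the future. They satisfy $z_{i+1}=f_1(z_i)$ for $i\neq i_0$, and $z_{i_0+1}=Y^s(f_1(z_{i_0}))$.

\medskip
\paragraph{\bf Closing the jump.}
Let $\beta=\prod_{j=0}^{L-1}\chi_{\om_{i_0+j}}\circ f_1^j$. For $0\leq j<L$, the point $f_1^j(z_i)$ is within $CD^L|s|$ of $z_{i+j}$, and $z_{i+j}$ is very close to the fixed compact set $\La^m_f\cap V_{\om_{i+j}}$. So $f_1^j(z_i)\in V_{\om_{i+j}}$.

Since the word occurs once, $\beta(z_{i_0})=1$ and $\beta(z_i)=0$ for $i\neq i_0$. Also $\beta$ vanishes near the orbits of $p$ and $q$ and on the orbit from $q$ to $p$. Hence $g=f_1[s\beta]$ has a heterodimensional cycle of co-index one in $V$. Finally $\|s\beta\|_{C^1}=O(LD^L|s|)$ goes to $0$ as $n\to\infty$, so $g\in\cV$. \qed

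\section{The zero entropy case: proof of Proposition \ref{p.zero}}\label{s.zero}

We perturb twice. After the first perturbation, the evolution of the height no longer depends on the coordinate $y$. The second one makes the resulting one-dimensional dynamics hyperbolic.

\subsection{Flattening}

\begin{lemma}\label{l.flat}
There is $g_1\in\cV$, with $d_1(f,g_1)\leq C\theta$ and $d_0(f,g_1)$ arbitrarily small, and a locally constant family $(H_\om)_{\om\in X}$ of smooth diffeomorphisms of $\RR$ with bounded second derivatives, such that:
\begin{itemize}
\item[--] $|H_\om'-c_{\om_0\om_1}|\leq C\theta$ on $\RR$;
\item[--] $t\circ g_1=H_\om\circ t$ near each point of $\La^\infty_{g_1}$ with itinerary $\om$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $k$ be large. Choose $\om^1,\dots,\om^N\in X$ representing all the words of $X$ on $[-k,k]$, and put $\rho=C\lambda^k$ with $C$ as in Lemma~\ref{l.curves}(3). Since the entropy is zero, $N\rho\to0$ as $k\to\infty$.

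We shall flatten $f$ near $N$ curves. The perturbation moves the central curves, so we first treat these $N$ curves as unknowns. Let $\mathcal K$ be the compact convex set of $N$-tuples $\Gamma=(\gamma_1,\dots,\gamma_N)$ of $1$-Lipschitz maps from $[-r,r]$ to the closed unit ball of $\RR^{d-1}$. We extend them to $\RR$ by constants.

\smallskip
\emph{A pseudo-distance.} For $p=(y,t)$, let $e_j(p)=\max(0,|y-\gamma_j(t)|-3\rho)$. A step from $p=(y,t)$ to $p'=(y',t')$ may be made at any one of the costs
$$c_0(p,p')=|p-p'|,\qquad c_j(p,p')=e_j(p)+|t-t'|+e_j(p')\quad(1\leq j\leq N).$$
Let $d_\Gamma(p,p')$ be the infimum of the total cost of finite chains from $p$ to $p'$.

If a chain uses some $j\geq1$ twice, we can replace the portion from the first use to the last by a single step of type $j$, without increasing the cost. So it is enough to consider chains using each $j\geq1$ at most once. Since $|p-p'|\leq2c_j(p,p')+6\rho$, this gives
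\begin{equation}\label{e.metric}
|p-p'|\leq2d_\Gamma(p,p')+6N\rho,\qquad |d_\Gamma-d_{\Gamma'}|\leq2N\|\Gamma-\Gamma'\|_\infty.
\end{equation}

\smallskip
\emph{The perturbation.} Write the height of $f_{ab}(y,t)$ as $c_{ab}t+u_{ab}(y,t)$. By \eqref{e.linear}, $u_{ab}$ is $\theta_1$-Lipschitz with $\theta_1=C\theta$. Define
$$u^\Gamma_{ab}(p)=\inf_{p'}\big(u_{ab}(p')+2\theta_1d_\Gamma(p,p')\big).$$
By \eqref{e.metric} we have $0\leq u_{ab}-u^\Gamma_{ab}\leq6\theta_1N\rho$. The function $u^\Gamma_{ab}$ is $2\theta_1$-Lipschitz for $d_\Gamma$. So it is $2\theta_1$-Lipschitz on $\RR^d$, and on each tube $\{|y-\gamma_j(t)|\leq3\rho\}$ it is a $2\theta_1$-Lipschitz function of $t$ alone.

Let $\tilde u^\Gamma_{ab}$ be its convolution with a smooth probability density supported in $B(0,\rho/2)$. On $\{|y-\gamma_j(t)|\leq2\rho\}$ it equals $U_{ab,j}(t)$, where $U_{ab,j}$ is smooth and $2\theta_1$-Lipschitz, with bounded second derivative. Put
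$$\psi_\Gamma=\sum_{ab}\chi_a\cdot(\chi_b\circ f)\cdot(\tilde u^\Gamma_{ab}-u_{ab})\circ\varphi_a^{-1},\qquad g_\Gamma=f[\psi_\Gamma].$$
Uniformly in $\Gamma$, we have $\|\psi_\Gamma\|_\infty\leq CN\rho$, and $\|D\psi_\Gamma\|_\infty\leq C\theta$ for $k$ large. By \eqref{e.size}, $g_\Gamma$ lies in $\cV$ and satisfies the required bounds.

\smallskip
\emph{A fixed point.} By \eqref{e.metric}, the map $\Gamma\mapsto g_\Gamma$ is continuous for $d_0$. By Lemma~\ref{l.curves}(3), the map sending $\Gamma$ to the restrictions to $[-r,r]$ of $\gamma_{g_\Gamma,\om^1},\dots,\gamma_{g_\Gamma,\om^N}$ is then a continuous self-map of $\mathcal K$. Schauder's theorem gives a fixed point $\Gamma$, and we set $g_1=g_\Gamma$.

Consider a point of $\La^\infty_{g_1}$ whose itinerary $\om$ agrees with $\om^j$ on $[-k,k]$. In its chart it satisfies $|y-\gamma_j(t)|\leq\rho$. Near this point $\chi_{\om_0}$ and $\chi_{\om_1}\circ f$ are equal to $1$. So the lemma holds with $H_\om(t)=c_{\om_0\om_1}t+U_{\om_0\om_1,j}(t)$.
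\end{proof}

\subsection{Staircases}
For $\ell>0$, let $T$ be the union of the intervals $T_k=[k\ell-\ell/4,k\ell+\ell/4]$, $k\in\ZZ$. A diffeomorphism $R$ of $\RR$ is an \emph{$\ell$-staircase} if, for every $t$,
\begin{equation}\label{e.stair}
\begin{aligned}
t\in T\ &\Longrightarrow\ R(t)\in\Int T\ \text{ and }\ |R'(t)|<1,\\
R(t)\notin\Int T\ &\Longrightarrow\ |R'(t)|>1.
\end{aligned}
\end{equation}

\begin{lemma}\label{l.stair}
For each small $\vartheta>0$ there is $n_0$ with the following property. Let $H_0,\dots,H_{n-1}$, $n\geq n_0$, be diffeomorphisms of $\RR$ such that the $\log|H_j'|$ are bounded and uniformly continuous, and such that $R=H_{n-1}\circ\dots\circ H_0$ satisfies $|\log|R'||\leq\vartheta n$. Then for $\ell$ small there are diffeomorphisms $\widetilde H_j$ whose composition is an $\ell$-staircase, such that $|\log(\widetilde H_j'/H_j')|\leq8\vartheta$, and $\sup|\widetilde H_j-H_j|\to0$ as $\ell\to0$.
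\end{lemma}

\begin{proof}
Since $T$ is symmetric, we may assume that $R$ is increasing. Put $E=e^{\vartheta n}$ and let $j(k)$ be the integer nearest to $R(k\ell)/\ell$. The function $j$ is non-decreasing, takes each value at most $E+1$ times, and has increments at most $E+1$.

Send the $T_k$, affinely and in order, onto intervals of length $\ell/(20E)$ contained in $\Int T_{j(k)}$ and at distance at least $\ell/(20E)$ from each other. Interpolate affinely on the gaps. A gap either is sent into $\Int T$, or has an image longer than $\ell/2$, in which case its slope exceeds $1$. After smoothing the corners just outside $T$, we get an $\ell$-staircase $\widetilde R$ with $1/(10E)\leq\widetilde R'\leq6E$. The map $S=R^{-1}\circ\widetilde R$ satisfies $|\log S'|\leq2\vartheta n+3$, and $\sup|S-\id|\to0$ as $\ell\to0$.

We now spread $S$ over the $n$ steps. For $x\in\RR$ let $S^x=(\id+e^xS)/(1+e^x)$. At each point, $\log(S^x)'$ is a $1$-Lipschitz function of $x$. For $n$ large, it is $\vartheta$-close to $0$ at $x=-3\vartheta n$ and $\vartheta$-close to $\log S'$ at $x=3\vartheta n$. Taking $n-1$ equally spaced values of $x$ in $[-3\vartheta n,3\vartheta n]$, endpoints included, we obtain
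$$\id=S_0,\ S_1,\ \dots,\ S_n=S\qquad\text{with}\qquad|\log S_{j+1}'-\log S_j'|\leq7\vartheta.$$
Let $P_j=H_{j-1}\circ\dots\circ H_0$ and $\widetilde H_j=P_{j+1}\circ S_{j+1}\circ S_j^{-1}\circ P_j^{-1}$. The composition of the $\widetilde H_j$ is $\widetilde R$. The $S_j$ converge uniformly to the identity as $\ell\to0$, and the two estimates follow by uniform continuity.
\end{proof}

\subsection{End of the proof}
Take $g_1$ from Lemma~\ref{l.flat}, with $d_0(f,g_1)<\mu$.

\medskip
\paragraph{\bf A tower.}
Since $X$ is minimal and infinite, it has a non-empty clopen subset $Z$ whose first return times are bounded and as large as we wish. Partition $Z$ into finitely many clopen sets $Z_i$ on which the return time $n_i$ and the maps $H_{i,j}=H_{\sigma^j\om}$, $0\leq j<n_i$, are constant. The sets $\sigma^jZ_i$ form a partition of $X$.

Extend the $Z_i$ to clopen subsets of $\Sigma$. For $m$ large, the sets $\sigma^jZ_i$ still induce a partition of $\Sigma_m$, in which $\sigma^{n_i}Z_i\subset Z=\bigcup_i Z_i$. Indeed these properties involve finitely many coordinates.

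By \eqref{e.neutral} with $\kappa=\theta$, if the return times are large enough then Lemma~\ref{l.stair} applies to each sequence $(H_{i,j})_j$, with $\vartheta=C\theta$. For $\ell$ small it gives maps $\widetilde H_{i,j}$ whose compositions $\widetilde R_i$ are $\ell$-staircases.

\medskip
\paragraph{\bf The second perturbation.}
The parts of $\La^\infty_{g_1}$ over the sets $\sigma^jZ_i$ are disjoint compact subsets of $M$. Choose neighborhoods $O_{i,j}$ of them and smooth functions $\chi_{i,j}\colon M\to[0,1]$ equal to $1$ on $O_{i,j}$. We take their supports disjoint, contained in $V\cap g_1^{-1}(V)$, and so small that $t\circ g_1=H_{i,j}\circ t$ there. These choices do not depend on $\ell$. Put
$$g_2=g_1\Big[\sum_{i,j}\chi_{i,j}\cdot(\widetilde H_{i,j}-H_{i,j})\circ t\Big].$$
Then $t\circ g_2=\widetilde H_{i,j}\circ t$ on $O_{i,j}$. By \eqref{e.size}, $d_0(g_1,g_2)\to0$ as $\ell\to0$, and $d_1(g_1,g_2)\leq C\theta$ for $\ell$ small. By upper semi-continuity we can fix $\ell$ so that, for every $g$ close to $g_2$ and every large $m$:
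\begin{itemize}
\item[--] $g\in\cV$ and $d_0(f,g)<\mu$;
\item[--] the part of $\La^m_g$ over $\sigma^jZ_i$ lies in $O_{i,j}$.
\end{itemize}

Choose a Kupka--Smale $g$ very close to $g_2$ in the $C^1$-topology. The central curves have slope at most $1$. So at any $(\om,t)\in\La_g^m$ with $\om\in Z_i$, the value and the derivative of $h^{n_i}_{g,\om}$ are uniformly close to those of $\widetilde R_i$. On a compact range of heights, the conditions \eqref{e.stair} are open. They therefore hold for the maps $h^{n_i}_{g,\om}$ at all these points.

\medskip
\paragraph{\bf Counting.}
Let $B$ be a loop of $\Sigma_m$, and consider the orbits of $P_g(B)$ at the times when the itinerary visits $Z$. By \eqref{e.stair} and periodicity, the heights of such an orbit are either always in $T$ or never in $T$. In the second case the orbit is repelling.

Fix one of these times. Two distinct orbits cannot have their heights in the same interval $T_k$: the segment between them would lie in $\La^m_g$ and be contracted by the return map, although its endpoints are fixed. So $N_g(B)$ is at most the number of intervals $T_k$ which meet $[-r,r]$. This bound does not depend on $m$, which proves Proposition~\ref{p.zero}. \qed

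\section{Consequences}\label{s.consequences}

\subsection{Far from homoclinic bifurcations: proof of Corollary \ref{c.far}}
The first item of Theorem~\ref{main} excludes aperiodic classes. Each class thus contains a periodic orbit, and a Kupka--Smale diffeomorphism has at most countably many of them. \qed

\subsection{Hyperbolicity: proof of Corollary \ref{c.hyp}}
Let $f\notin\HT$ be generic, with hyperbolic homoclinic classes. A robust heterodimensional cycle would put two hyperbolic sets with different stable dimensions in one chain-recurrence class. By the shadowing lemma this class would contain periodic points, so by \cite{BC} it would be a homoclinic class, and it would not be hyperbolic. Hence $f$ has no robust cycle and, by Theorem~\ref{main}, no aperiodic class.

Every chain-recurrence class is therefore hyperbolic. A hyperbolic class is isolated in the chain-recurrent set, so there are finitely many classes and $f$ is hyperbolic. \qed

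\begin{thebibliography}{AGPP}

\bibitem[AGPP]{AGPP} R. Aliaga, C. Gartland, C. Petitjean, A. Proch\'azka, Purely 1-unrectifiable metric spaces and locally flat Lipschitz functions. \emph{Trans. Amer. Math. Soc.} \textbf{375} (2022).

\bibitem[B]{B} C. Bonatti, Towards a global view of dynamical systems, for the $C^1$-topology. \emph{Ergodic Theory Dynam. Systems} \textbf{31} (2011).

\bibitem[BC]{BC} C. Bonatti, S. Crovisier, R\'ecurrence et g\'en\'ericit\'e. \emph{Invent. Math.} \textbf{158} (2004).

\bibitem[BD1]{BD1} C. Bonatti, L. D\'\i az, On maximal transitive sets of generic diffeomorphisms. \emph{Publ. Math. IH\'ES} \textbf{96} (2002).

\bibitem[BD2]{BD2} C. Bonatti, L. D\'\i az, Robust heterodimensional cycles and $C^1$-generic dynamics. \emph{J. Inst. Math. Jussieu} \textbf{7} (2008).

\bibitem[CKP]{CKP} V. Chigarev, A. Kazakov, A. Pikovsky, Attractor-repeller collision and the heterodimensional dynamics. arXiv:2305.18172.

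\bibitem[C1]{C1} S. Crovisier, Periodic orbits and chain-transitive sets of $C^1$-diffeomorphisms. \emph{Publ. Math. IH\'ES} \textbf{104} (2006).

\bibitem[C2]{C2} S. Crovisier, Birth of homoclinic intersections: a model for the central dynamics of partially hyperbolic systems. \emph{Ann. of Math.} \textbf{172} (2010).

\bibitem[C3]{C3} S. Crovisier, Partial hyperbolicity far from homoclinic bifurcations. \emph{Adv. Math.} \textbf{226} (2011). arXiv:0809.4965.

\bibitem[CP]{CP} S. Crovisier, E. Pujals, Essential hyperbolicity and homoclinic bifurcations: a dichotomy phenomenon/mechanism for diffeomorphisms. \emph{Invent. Math.} \textbf{201} (2015). arXiv:1011.3836.

\bibitem[CSY]{CSY} S. Crovisier, M. Sambarino, D. Yang, Partial hyperbolicity and homoclinic tangencies. \emph{J. Eur. Math. Soc.} \textbf{17} (2015). Statements are numbered as in arXiv:1103.0869.

\bibitem[F]{F} J. Franks, Necessary conditions for stability of diffeomorphisms. \emph{Trans. Amer. Math. Soc.} \textbf{158} (1971).

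\bibitem[HPS]{HPS} M. Hirsch, C. Pugh, M. Shub, \emph{Invariant manifolds}. Lecture Notes in Math. \textbf{583}, Springer (1977).

\bibitem[KV]{KV} V. Kleptsyn, D. Volk, Physical measures for nonlinear random walks on interval. \emph{Mosc. Math. J.} \textbf{14} (2014).

\bibitem[M]{M} R. Ma\~n\'e, Expansive homeomorphisms and topological dimension. \emph{Trans. Amer. Math. Soc.} \textbf{252} (1979).

\bibitem[P]{P} J. Palis, A global view of dynamics and a conjecture on the denseness of finitude of attractors. \emph{Ast\'erisque} \textbf{261} (2000).

\bibitem[PS]{PS} E. Pujals, M. Sambarino, Homoclinic tangencies and hyperbolicity for surface diffeomorphisms. \emph{Ann. of Math.} \textbf{151} (2000).

\bibitem[W]{W} X. Wang, Hyperbolicity versus weak periodic orbits inside homoclinic classes. arXiv:1504.03153.

\bibitem[Y]{Y} J. Yang, Lyapunov stable chain recurrent classes. Preprint (2007).

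\bibitem[Z]{Z} Z. Zhang, On topological genericity of the mode-locking phenomenon. arXiv:1712.02481.

\end{thebibliography}

\end{document}
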